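# Fluctuations of the range of critical branching random walk in every dimension $d\ge 4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R_n$ be the number of sites of $\mathbb Z^d$ visited by a critical branching random walk conditioned to have $n$ particles in total. We find the limit law of the fluctuations of $R_n$ in every dimension $d\ge4$. They are Gaussian of order $\sqrt n$ for $d\ge7$, and Gaussian of order $\sqrt{n\log n}$ for $d=6$. For $d=5$ and $d=4$ they have orders $n^{3/4}$ and $n/\log^2n$, and the limit is a non-Gaussian renormalized self-intersection local time of integrated super-Brownian excursion. For $d=4$ the centering contains a universal $\log\log n$ correction.

## 1. Introduction

Let $\mu$ be an offspring law with mean $1$, variance $\sigma^2>0$ and a finite exponential moment. Let $\theta$ be a symmetric law on $\mathbb Z^d$ with a finite exponential moment and covariance matrix $Q$, whose support generates $\mathbb Z^d$. Simple random walk is allowed.

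Let $T$ be a plane $\mu$-Galton–Watson tree with independent $\theta$-distributed steps on its edges. Let $S_v$ be the sum of the steps from the root to $v$, and put $R(T)=\#\{S_v:v\in T\}$. Let $T_n$ be $T$ conditioned on $|T|=n$, where $n$ ranges over the possible sizes, and put $R_n=R(T_n)$.

### Previous results

For $d\le3$, Le Gall and Lin [LL2] proved that $n^{-d/4}R_n$ has a random limit in law. For $d\ge5$ they proved that $R_n/n$ converges in probability to a constant $q>0$ [LL1]. For $d=4$,
$$\frac{\log n}{n}R_n\to a:=\frac{16\pi^2\sqrt{\det Q}}{\sigma^2}\quad\text{in probability}.$$
This is due to [LL1] for geometric $\mu$ and to Zhu [Z] in general.

For ordinary random walk, the fluctuations of the range were found by Jain and Pruitt [JP] for $d\ge3$ and by Le Gall [LG] for $d=2$. Bai and Hu [BH] pose the corresponding problem for $R_n$, $d\ge4$, and describe it as open even in high dimensions. Theirs is the strongest result I know of. It concerns a stationary variant of the range on an infinite tree, with geometric offspring and simple random walk steps. They prove linear variance for $d>8$ and a central limit theorem for $d>16$. Their heuristics suggest variance of order $n$ for $d\ge7$ and $n\log n$ for $d=6$.

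### New results

Let $\mathcal I$ be integrated super-Brownian excursion (ISE): the occupation measure of standard Brownian motion in $\mathbb R^d$ indexed by the continuum random tree (CRT) coded by twice the normalized Brownian excursion. Let $g_\varepsilon$ be the $\mathcal N(0,\varepsilon\,\mathrm{Id})$ density, and put $\alpha_\varepsilon=\iint g_\varepsilon(x-y)\,\mathcal I(dx)\mathcal I(dy)$.

**Proposition 1.** In dimensions $4$ and $5$ respectively, the limits
$$\gamma_4=\lim_{\varepsilon\to0}\Big(\alpha_\varepsilon-\int_0^1x\,g_{x+\varepsilon}(0)\,dx\Big),\qquad \gamma_5=\lim_{\varepsilon\to0}\Big(\alpha_\varepsilon-\int_0^\infty x\,g_{x+\varepsilon}(0)\,dx\Big)$$
exist in $L^2$. They are neither constant nor Gaussian.

Renormalizations of this kind for superprocesses go back to Rosen [R].

**Theorem 2.** The following hold in distribution, with $\mathcal N$ a standard normal variable.

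1. If $d=4$, there is a constant $b=b(\mu,\theta)$ such that
$$\frac{\log^2n}{an}\Big(R_n-\frac{an}{\log n}\Big)-4\log\log n\ \Rightarrow\ b-8\pi^2\gamma_4 .$$
2. If $d=5$,
$$\frac{R_n-qn}{n^{3/4}}\ \Rightarrow\ -\frac{q^2\sigma^{5/2}}{2\sqrt{\det Q}}\,\gamma_5 .$$
3. If $d=6$,
$$\frac{R_n-qn}{\sqrt{n\log n}}\ \Rightarrow\ \frac{q^2\sigma^3}{16\pi^3\sqrt{\det Q}}\,\mathcal N .$$
4. If $d\ge7$, there is $\kappa\in(0,\infty)$ such that $(R_n-qn)/\sqrt n\Rightarrow\kappa\mathcal N$.

Convergence of moments is not claimed. The proof of part 1 also sharpens Zhu's hitting estimate for a point. Write $\|x\|=|Q^{-1/2}x|$.

**Theorem 3.** If $d=4$, there is a constant $c$ such that, as $x\to\infty$,
$$\mathbb P(T\text{ visits }x)=\frac{2}{\sigma^2\|x\|^2\,\big(\log\|x\|-\log\log\|x\|+c+o(1)\big)}.$$

For branching Brownian motion, expansions of this kind were obtained in [BHJ].

### Method

We decompose the range according to the tree distance between particles that occupy the same site. Truncation by tree distance is also used in [BH]. At each scale we compare the loss of range with a smoothed intersection count, in the spirit of [LG]. All these estimates are made on the unconditioned tree.

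We pass to $T_n$ by removing one or two subtrees of small macroscopic size, which randomizes the total size. When the two removed subtrees are disjoint in space, inclusion–exclusion recovers the range exactly.

## 2. Preliminaries

Write $|v|$ for the generation of $v$, $\rho$ for graph distance, $\prec$ for strict depth-first order, and $u\wedge v$ for the last common ancestor. The subtree rooted at $v$ is $T^v$. Let $Z_k$ be the size of generation $k$, let $N_k=Z_0+\dots+Z_{k-1}$, and let $\mathrm{ht}$ denote height. Constants $c,C$ depend only on $\mu,\theta$ unless indicated.

We use the following known facts.

* **(F1)** [K] We have $\pi_n:=\mathbb P(|T|=n)\sim cn^{-3/2}$ and $\mathbb P(\mathrm{ht}(T)\ge k)\le C/k$. The proportion of leaves in $T_n$ tends to $\mu(0)$ in probability.
* **(F2)** [DJ] The expected number of vertices of $T_n$ at distance $k$ from the root, or from a uniform vertex, is at most $C(1+k)$.
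* **(F3)** [A2, JM] With $s=\sqrt n/\sigma$, the empirical measure of the points $(sQ)^{-1/2}S_v$, $v\in T_n$, converges in law to $\mathcal I$. Both $\mathrm{ht}(T_n)/\sqrt n$ and $\max_v|S_v|/n^{1/4}$ are tight.
* **(F4)** [A2] The subtree of the CRT spanned by $k$ independent uniform points has one of $(2k-5)!!$ labelled binary shapes. The shape and the $2k-3$ edge lengths have joint density $Le^{-L^2/2}$, where $L$ is the total length.

### 2.1 Skeletons

The *skeleton* of $v_1,\dots,v_k\in T$ is the marked plane tree formed by these vertices and their ancestors. If a vertex $x$ has $c_x$ children in a skeleton $\mathfrak t$, put
$$\mathrm{wt}(\mathfrak t)=\prod_{x\in\mathfrak t}\sum_j\binom j{c_x}\mu(j).$$
The branching property gives
$$\mathbb E\sum_{(v_i)\text{ with skeleton }\mathfrak t}F=\mathrm{wt}(\mathfrak t)\,\mathbb E_{\mathfrak t}F .$$
Under $\mathbb P_{\mathfrak t}$, each $x\in\mathfrak t$ independently has $j$ children with probability proportional to $\binom j{c_x}\mu(j)$. Its skeleton children are placed uniformly among them, and its other children start independent copies of $T$. The steps remain i.i.d.

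The factor of $x$ in the weight is $1$ if $c_x\le1$ and $\sigma^2/2$ if $c_x=2$. For fixed $k$, weights are bounded, and a skeleton is specified by one of finitely many shapes and at most $2k-1$ lengths. In particular,
$$\mathbb EN_L^k\le C_kL^{2k-1},\qquad \mathbb EZ_L^k\le C_kL^{k-1}.\tag{1}$$

Let $T^*$ be the infinite version of the case $k=1$. It has a marked vertex $o$ with ancestors $o_1,o_2,\dots$, each having a size-biased number of children. The mean number of $u\prec o$ at distance $j\ge1$ from $o$ is
$$1+(j-1)\sigma^2/2.\tag{2}$$

The *leg* of a marked vertex in a skeleton is its distance to the subtree spanned by the root and the other marked vertices. The description of $\mathbb P_{\mathfrak t}$ gives:

**(I)** If all legs exceed $2h$, the balls of radius $h$ around the marked vertices, with their steps, are independent copies of the corresponding ball around $o$ in $T^*$. They are independent of the steps on the remaining skeleton edges.

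### 2.2 Two overlapping paths

Let $p_j=\theta^{*j}$, $\tilde p_t=\frac12(p_{\lfloor t\rfloor}+p_{\lfloor t\rfloor+1})$ and $c_Q=(2\pi)^{-d/2}/\sqrt{\det Q}$. The walk has period $1$ or $2$. Put $\mathrm{par}(j)=1$ in the first case and $\mathrm{par}(j)=1+(-1)^j$ in the second. Define
$$\Theta(A,B,z;\xi,\xi')=\sum_xp_z(x)p_A(x+\xi)p_B(x+\xi'),\qquad D=AB+Az+Bz .$$
If two paths share $z$ edges and have $A$ and $B$ further edges, then $\Theta(A,B,z;0,0)$ is the probability that both have displacement zero. Let $m_2\le m_3$ be the two largest of $1+A,1+B,1+z$.

**Lemma 4.** We have $\Theta\le C(m_2m_3)^{-d/2}$. If $D>0$, and $\xi,\xi'$ are even sites in the periodic case, then
$$\Theta=c_Q^2D^{-d/2}\Big[\mathrm{par}(A+z)\,\mathrm{par}(B+z)+O\Big(\frac{1+|\xi|^2+|\xi'|^2}{m_2}\Big)\Big].$$

*Proof.* For the bound, estimate the two factors with the largest indices by their suprema and sum the third. For the expansion, write
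$$\Theta=(2\pi)^{-2d}\iint\hat\theta(\lambda)^A\hat\theta(\lambda')^B\hat\theta(\lambda+\lambda')^z\cos(\lambda\cdot\xi+\lambda'\cdot\xi')\,d\lambda\,d\lambda'.$$
Use as coordinates the two of $\lambda,\lambda',\lambda+\lambda'$ with the largest exponents. Near the origin, use $\log\hat\theta(\lambda)=-\frac12\lambda\cdot Q\lambda+O(|\lambda|^4)$ and $\cos y=1+O(y^2)$. The Gaussian integral is $c_Q^2D^{-d/2}$. All three frequencies have scale at most $m_2^{-1/2}$, which gives the stated error.

In the periodic case there are three more points where the integrand has modulus one, and they supply the parity factors. The remaining region contributes $O(m_3^{-d/2}e^{-cm_2})$. ∎

### 2.3 Escape probabilities

For $0<r\le\infty$ put
$$\chi_v^r=\mathbf 1\{\text{no }u\prec v\text{ has }\rho(u,v)\le r\text{ and }S_u=S_v\}.$$
Thus $R(T)=\sum_v\chi^\infty_v$, and $\chi^r\equiv1$ for $r<1$. In $T^*$, put $q_r=\mathbb E\chi_o^r$ and $q=q_\infty$.

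**The case $d\ge5$.** By (2),
$$0\le q_r-q\le Cr^{2-d/2}.\tag{3}$$
Let $\mathcal U$ be the event that $o$ is a leaf and is the only vertex of $T^*$ at $S_o$. We claim that $q\ge\mathbb P(\mathcal U)>0$.

Fix $y\ne0$ in the support of $\theta$. With positive probability the subtree rooted at $o_k$ has height $k$ and all its steps equal $y$, except that the steps into last-generation vertices other than $o$ equal $-y$. The rest of $T^*$ is independent of this event. Its expected number of visits to $S_{o_k}+ky$ is at most $C\sum_jjp_j(ky)$, which is less than $1$ for large $k$. This proves the claim.

**The case $d=4$.** The sequence $W_j=S_{o_j}-S_o$ is a $\theta$-walk. Let $\tau$ be the first $j\ge1$ such that $o_j$, or a subtree attached to $o_j$ to the left of the ancestral line, visits $S_o$. Then $\tau$ is a killing time for $W$, with a site-dependent killing probability $\mathbf r(x)$, and
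$$\mathbb P(\tau>k)=\mathbb E\sum_{|v|=k}\chi_v^\infty .$$
We use two results of Zhu [Z, Theorem 1.1 and Proposition 3.2], stated in our notation:

* **(Z1)** $\mathbb P(T\text{ visits }x)\sim2/(\sigma^2\|x\|^2\log\|x\|)$.
* **(Z2)** The probability that $W$ leaves the ball of radius $L$ before time $\tau$ is asymptotic to $a/(4\log L)$.

The exit time lies in $[L^{2-\varepsilon},L^{2+\varepsilon}]$ except with probability $o(1/\log L)$. Hence $\mathbb P(\tau>k)\sim a/(2\log k)$. A union bound over descendants of $o_k$ at distance more than $r$ from $o$ gives
$$\mathbb P(\tau>r)\le q_r\le\mathbb P(\tau>k)+Ck/r.$$
Taking $k=\lfloor r/\log^2r\rfloor$, we obtain
$$q_r\sim\frac a{2\log r}.\tag{4}$$

### 2.4 Local functionals

Call $\phi=(\phi_v)$ *$\ell$-local* if $\phi_v$ is a fixed function of the ball of radius $\ell$ around $v$, including its genealogy, order and steps. Put
$$\bar\phi=\mathbb E\phi_o(T^*),\qquad\phi^\circ=\phi-\bar\phi,\qquad\phi(I)=\sum_{|v|\in I}\phi_v .$$
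We write $\phi(T)$ for the sum over all vertices. Note that $\mathbb E\phi^\circ(\{k\})=0$ for $k\ge\ell$. For $p\in\{2,4\}$ define
$$[\phi]_{\ell,p}=\ell^{1/p-1}\max\{\|\phi(I)\|_p:\ I\subset[0,2\ell)\text{ an interval}\}.$$

**Lemma 5.**

(a) $|\bar\phi|\le C[\phi]_{\ell,p}/\ell$.

(b) If $L\ge\ell$ and $I\subset[0,L)$ is an interval, then $\|\phi^\circ(I)\|_p\le CL^{1-1/p}[\phi]_{\ell,p}$.

(c) If $I$ is a union of $j$ blocks $[i\ell,(i+1)\ell)$, then $\|\phi^\circ(I)\|_2\le C\sqrt{j\ell}\,[\phi]_{\ell,2}$.

*Proof.* Normalize $[\phi]_{\ell,p}=1$. Since $\ell\bar\phi=\mathbb E\phi([\ell,2\ell))$ and $\mathbb P(Z_\ell>0)\le C/\ell$, Hölder's inequality gives (a). With (1), this gives $[\phi^\circ]_{\ell,p}\le C$.

Let $V_i$ be the contribution of block $i$ to $\phi^\circ(I)$. The term $V_0$ is already bounded. For $i\ge1$, given the generations up to $(i-1)\ell$, $V_i$ is a sum of $Z_{(i-1)\ell}$ independent centered copies of some $\phi^\circ(I')$ with $I'\subset[\ell,2\ell)$. Each copy has second moment at most $C\ell$, by Hölder again when $p=4$.

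Hence $\mathbb EV_i^2\le C\ell$. When $p=4$ and $i\ell\le L$, also $\mathbb EV_i^4\le C(\ell^3+L\ell^2)$. The variable $V_i$ is determined by the generations up to $(i+2)\ell$, so the $V_i$ are martingale differences along each residue class modulo $3$. Now use Burkholder's inequality in the form $\|\sum V_i\|_p^2\le C\sum\|V_i\|_p^2$. ∎

For $\ell$-local $\phi,\psi$ and $k,k'\ge\ell$, the same branching argument shows that $\mathbb E[\phi^\circ(\{k\})\psi^\circ(\{k'\})]$ depends only on $k-k'$ and vanishes if $|k-k'|\ge2\ell$. Therefore
$$\langle\phi,\psi\rangle=\lim_{L\to\infty}L^{-1}\mathbb E\big[\phi^\circ([0,L))\,\psi^\circ([0,L))\big]$$
exists. For intervals $I\subset[\ell,\infty)$ with $|I|\ge2\ell$, the covariance is affine in $|I|$, so
$$\mathbb E[\phi^\circ(I)\psi^\circ(I)]=|I|\langle\phi,\psi\rangle+O(\ell[\phi]_{\ell,2}[\psi]_{\ell,2}).\tag{5}$$

Let $\zeta_v$ be the number of children of $v$ minus one. Then $\zeta([0,L))=Z_L-1$, $\langle\zeta,\zeta\rangle=\sigma^2$ and $\zeta(T)=-1$. Define
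$$\Gamma(\phi)=\min_\beta\langle\phi-\beta\zeta,\phi-\beta\zeta\rangle=\langle\phi,\phi\rangle-\langle\phi,\zeta\rangle^2/\sigma^2 .$$
Then $\sqrt\Gamma$ is a seminorm, and $\sqrt{\Gamma(\phi)}\le C[\phi]_{\ell,2}$.

## 3. The loss of range at one scale

For real $r\ge1/2$ and $t\ge0$, put
$$Y^r=\chi^r-\chi^{2r},\qquad J_v^{r,t}=\sum_{u\prec v,\ r<\rho(u,v)\le2r}\tilde p_t(S_u-S_v),\qquad b_r=q_r^2r^{3-d/2}.$$
For functionals at scale $r$, write $[\,\cdot\,]=[\,\cdot\,]_{\ell,2}$ with $\ell=\lceil2r\rceil$.

**Proposition 6.** If $d\ge7$, then $[Y^r]\le Cr^{-1/2}$. If $d\in\{4,5,6\}$, then
$$[Y^r]\le Cb_r,\qquad[J^{r,t}]\le Cr^{3-d/2},$$
and for $t\le r$ and large $r$,
$$[Y^r-q_r^2J^{r,t}]\le Cb_r\big((t/r)^{1/4}+\varepsilon_r\big).\tag{6}$$
Here $\varepsilon_r\to0$, and for $d=5,6$ one can take $\varepsilon_r=\log^{-2}r$.

*Proof.* We may assume $r$ is large. Put $h=\lfloor r/\log^{16}r\rfloor$. All vertices involved have generation $O(r)$.

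**Step 1: counting.** Second moments are sums over skeletons of two pairs $(u,v)$, $(u',v')$, each at distance in $(r,2r]$. Let $A,B,z$ describe the two paths as in §2.2, and put $m=1+A+B$. Since $A+z$ and $B+z$ lie in $(r,2r]$, we have $m_3\asymp r$ and $m_2\asymp m$.

At most $Cr^3M^4$ skeletons have $m\in[M,2M)$. For $M\ge r/2$ this follows from the total count $O(r^7)$. For smaller $M$ the paths overlap. One then chooses four pendant lengths below $2M$, the length $z$, the position of the oldest vertex on the union of the paths, and its generation.

By Lemma 4, the second moment of the number of coinciding pairs is therefore at most
$$C\sum_{M\le Cr\text{ dyadic}}r^3M^4(rM)^{-d/2}.$$
This is $O(r^{7-d})$ for $d\le7$ and $O(1)$ for $d\ge7$. Since $Y_v^r$ is at most the number of coinciding pairs $(u,v)$, the claim for $d\ge7$ follows. Using the kernel $\tilde p_t$ amounts to increasing $A$ and $B$, so the bound on $J^{r,t}$ follows too.

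From now on $d\le6$. For $y\le r$,
$$\sum_Mr^3M^4(rM)^{-d/2}\min(1,y/M)\le Cr^{7-d}(y/r)^{1/2}.\tag{7}$$
Call a pair *irregular* if its distance is within $h$ of $r$ or $2r$. Call a skeleton *degenerate* if one of its pairs is irregular or some leg is at most $2h+1$. Degeneracy confines one length parameter to $O(h)$ values. By (7), degenerate skeletons contribute $O(r^{7-d}(h/r)^{1/2})$.

**Step 2: factoring out local escape.** Put
$$H_v=\sum_{u\prec v,\ r<\rho(u,v)\le2r}\chi_u^h\chi_v^h\mathbf 1\{S_u=S_v\},$$
and let $X(u,v)=\chi_u^h\chi_v^h\mathbf 1\{S_u=S_v\}-q_h^2\tilde p_t(S_u-S_v)$. If all legs of $\mathfrak t$ exceed $2h$, we claim that
$$\begin{aligned}\mathbb E_{\mathfrak t}[X(u,v)X(u',v')]={}&q_h^4c_Q^2\,(\mathrm{par}(A+z)-1)(\mathrm{par}(B+z)-1)\,D^{-d/2}\\&+O\Big((rm)^{-d/2}\big(h/m+q_h^4\min(1,t/m)\big)\Big).\end{aligned}\tag{8}$$

Expand the product into four terms, noting that $A,B>4h$. For a factor containing $\chi_u^h\chi_v^h$, condition on the two balls of radius $h$. This replaces $A$ by $A-2h$ and introduces an even shift $\xi$ with $\mathbb E|\xi|^2\le Ch$. By (I), the escape indicators are independent with mean $q_h$.

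A factor $\tilde p_t$ instead adds $\lfloor t\rfloor$ or $\lfloor t\rfloor+1$ to $A$ with equal probabilities, so its parity factor averages to one. The same statements hold for the second pair and $B$. Each of these changes, of size $y$ say, alters $D^{-d/2}$ by a relative amount $O(\min(1,y/m))$. Lemma 4 now gives (8).

The main term of (8) vanishes for aperiodic walks. In the periodic case, sum it over the leg of $u$ with everything else fixed. The sum alternates and its terms decrease in modulus. It is thus bounded by its first term, which comes from a degenerate skeleton. Using (7) and $q_h\asymp q_r\ge c/\log r$, we get
$$[H-q_h^2J^{r,t}]\le Cb_r\big((t/r)^{1/4}+\log^{-2}r\big).\tag{9}$$

**Step 3: comparing $H$ and $Y^r$.** Call $w$ a *witness* for $(u,v)$ if
$$S_w=S_v,\qquad\rho(w,v)\le2r,\qquad\rho(w,\{u,v\})>h.$$
Let $F_v$ count the regular pairs contributing to $H_v$ that have a witness, and $G_v$ those that have none. Let $F'_v$ count all irregular coinciding pairs $(u,v)$.

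Suppose $u$ is counted by $G_v$. Any other $w\prec v$ at $S_v$ with $\rho(w,v)\le2r$ lies within $h$ of $u$, since there is no witness and $\chi_v^h=1$. Thus $u\prec w$ and $\rho(w,v)>r$. It follows that $Y_v^r=1$ and that $u$ is the first vertex at $S_v$ within distance $2r$ of $v$. Hence $G_v\le Y_v^r$.

Conversely, if $Y_v^r=1$, then $\chi_v^h=1$, and that first vertex $u$ either forms an irregular pair with $v$ or has $\chi_u^h=1$. So $Y^r$ and $H$ both lie between $G$ and $G+F+F'$, and
$$|Y^r-H|\le F+F'.$$
Step 1 gives $[F']\le Cb_r\log^{-2}r$.

**Step 4: triple points.** Let $\mathbf F=F([0,2\ell))$. For each pair it counts, let $w$ be the first witness, and now put $m=\rho(w,\{u,v\})>h$. At most $Cr^3M^2$ skeletons of $(u,v,w)$ have $m\in[M,2M)$. Lemma 4, applied to the three arms of the tripod, bounds the probability of $S_u=S_v=S_w$ by $C(rM)^{-d/2}$. For $d=5,6$, summing gives $\mathbb E\mathbf F\le Cb_rh^{-1/2}$.

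For $d=4$, put $h'=\lfloor\sqrt r\rfloor$. Skeletons with a leg at most $2h'$, with $m\le h+h'$, or with $\rho(w,v)>2r-h'$ contribute $O(rh'/h)$. For any other skeleton, minimality of $w$ forces $\chi_w^{h'}=1$, and we also have $\chi_u^{h'}=\chi_v^{h'}=1$. By (I), this gains a factor $Cq_{h'}^3$. Thus
$$\mathbb E\mathbf F\le Crq_{h'}^3\log(r/h)+Crh'/h\le Cb_r\frac{\log\log r}{\log r}.$$

In all cases $\mathbb E\mathbf F\le C\omega b_r$, where $\omega=h^{-1/2}$ for $d=5,6$ and $\omega=\log\log r/\log r$ for $d=4$.

Set $t'=r\omega^{1/10}$ and $\mathbf K=q_h^2J^{r,t'}([0,2\ell))$. Since $\mathbf K\le Cq_h^2t'^{-d/2}N_{Cr}^2$, (1) gives $\mathbb E\mathbf K^3\le Cr^2b_r^3\omega^{-9/10}$. Therefore
$$\mathbb E\min(\mathbf F,\mathbf K)^2\le(\mathbb E\mathbf F)^{1/2}(\mathbb E\mathbf K^3)^{1/2}\le Crb_r^2\omega^{1/20}.$$
As $0\le F\le H$, we have $\mathbf F\le\min(\mathbf F,\mathbf K)+|H([0,2\ell))-\mathbf K|$. With (9), this yields
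$$[F]\le Cb_r(\omega^{1/40}+\log^{-2}r).$$

Finally, (3) and (4) allow us to replace $q_h$ by $q_r$. This proves (6). Taking $t=0$ gives $[Y^r]\le Cb_r$. ∎

## 4. Removing the conditioning on size

Fix $\delta\in(0,1/10)$. Call $v$ a *cut vertex* if $\delta n\le|T^v|\le2\delta n$. Let $M_1$ count the cut vertices of $T_n$. Let $M_2$ count ordered pairs of distinct cut vertices, neither an ancestor of the other.

For $j=1,2$, let $\mathbb P_j$ be the law of $T_n$ biased by $M_j$, with a uniformly chosen cut vertex or pair marked. Let $T^{(1)},\dots,T^{(j)}$ be the subtrees rooted at the marks. Let the *core* $T^{(0)}$ be the tree left after deleting the strict descendants of the marks.

**Lemma 7.** For fixed $\delta$ and large $n$:

(a) The law of the whole tree under $\mathbb P_j$ is within $C\sqrt\delta$ of that of $T_n$ in total variation.

(b) Given their sizes, $T^{(0)},\dots,T^{(j)}$ are independent, and $T^{(1)},\dots,T^{(j)}$ are size-conditioned trees. The law of the marked core is at most $C$ times that of a size-conditioned tree with $j$ independent uniform marks.

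(c) Under $\mathbb P_1$, up to $o(1)$ in total variation, $T^{(0)}$ and $T^{(1)}$ each have the law of $T$ biased by a function of $x=|T|/n$. These functions are $x(1-x)^{-3/2}\mathbf 1_{[1-2\delta,1-\delta]}$ and $(1-x)^{-1/2}\mathbf 1_{[\delta,2\delta]}$ respectively.

(d) If $T'$ is $T^{(0)}$, $T^{(0)}\cup T^{(1)}$ or $T^{(0)}\cup T^{(2)}$, then for every set $\mathcal A$ of trees with steps,
$$\mathbb P_2\big(T'\in\mathcal A,\ \mathrm{ht}(T')\le\sqrt n/\delta\big)\le C_\delta\sqrt n\;\mathbb P(T\in\mathcal A).$$

*Proof.* As in [A1], the Galton–Watson probability of a tree is the product of the probabilities of its core and its $j$ subtrees, divided by $\mu(0)^j$. The marks may be any distinct leaves of the core. Together with (F1), this gives (b) and (c), and
$$\mathbb EM_j=(1+O(\delta))\,\bar M^j,\qquad \bar M:=n\,\mathbb P(\delta n\le|T|\le2\delta n)\asymp\sqrt{n/\delta}.$$

By the same factorization, the expected number of $v\in T_k$ with at least $k/2$ vertices in their subtree is at most
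$$C\sum_{k/2\le i\le k}(k-i+1)\pi_{k-i+1}\pi_i/\pi_k\le C\sqrt k.$$
Hence $\mathbb E(M_1^2-M_2)\le C\bar M\sqrt{\delta n}\le C\delta\bar M^2$. It follows that $\mathbb E(M_1/\bar M-1)^2\le C\delta$, and then that $\mathbb E|M_j/\bar M^j-1|\le C\sqrt\delta$. This proves (a).

For (d), the density of the core with respect to $T$ is at most
$$\frac{Cn^2}{\pi_n\mathbb EM_2}\max_k\sum_{k_1+k_2=k}\pi_{k_1}\pi_{k_2}\le C_\delta\sqrt n,$$
where $k_1,k_2\in[\delta n,2\delta n]$. The density of $T^{(0)}\cup T^{(1)}$ is at most $C_\delta/n$ times the number of choices of a cut vertex and a leaf in it. Each generation has at most $1/\delta$ cut vertices, so under the height restriction there are at most $C_\delta n^{3/2}$ choices. ∎

## 5. Dimensions four and five

Put $s=\sqrt n/\sigma$ and
$$\lambda_n=\frac{q_s^2n^2s^{-d/2}}{2\sqrt{\det Q}}\asymp\sqrt n\,b_s .$$
Fix $\varepsilon\in(0,1)$ and a large power of two $K$, and let $t=\varepsilon s$. In this section $r$ ranges over $s2^{\mathbb Z}\cap[\frac12,Ks)$. For any finite tree with steps, define
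$$\Phi(T)=R(T)+q_s^2\sum_{u\prec v}\tilde p_t(S_u-S_v)-\Big(q_{Ks}+q_s^2\sum_r\overline{J^{r,t}}\Big)|T| .$$

**The unconditioned tree.** If $\mathrm{ht}(T)<Ks/2$, telescoping gives
$$\Phi(T)=-\sum_r(Y^r-q_s^2J^{r,t})^\circ([0,Ks)).$$
Use the separate bounds of Proposition 6 for $r\le\sqrt\varepsilon s$. For the finitely many larger scales, use (6) and $q_r/q_s\to1$. For large $n$ this gives
$$\sum_r[Y^r-q_s^2J^{r,t}]\le CK\varepsilon^{1/8}b_s.$$
By Lemma 5(b) and Chebyshev's inequality, for every $\eta>0$,
$$\limsup_n\sqrt n\;\mathbb P\big(|\Phi(T)|>\eta\lambda_n,\ \mathrm{ht}(T)<Ks/2\big)\le CK^3\varepsilon^{1/4}\eta^{-2}.\tag{10}$$

**The conditioned tree.** Under $\mathbb P_2$, consider the event that the height is at most $\sqrt n/\delta$ and the sets of sites visited by $T^{(1)}$ and $T^{(2)}$ are at distance at least $\delta^{1/8}n^{1/4}$. Its probability tends to $1$ as $n\to\infty$ and then $\delta\to0$. Indeed, Lemma 7(a,b) and (F3) control the height and show that the subtrees have spatial radius of order $(\delta n)^{1/4}$. They also show that the marks are separated at scale $n^{1/4}$, since two points sampled from $\mathcal I$ are almost surely distinct.

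On this event the two subtrees visit disjoint sets. By inclusion–exclusion, $\Phi$ of the whole tree equals
$$\Phi(T^{(0)}\cup T^{(1)})+\Phi(T^{(0)}\cup T^{(2)})-\Phi(T^{(0)})+\mathcal E,$$
where $\mathcal E$ comes from the pairs with one vertex in each subtree and satisfies
$$0\le\mathcal E\le q_s^2n^2\sup_{|x|\ge\delta^{1/8}n^{1/4}}\tilde p_t(x).$$
By the local limit theorem, $\mathcal E/\lambda_n\to0$ as $n\to\infty$ and then $\varepsilon\to0$. For $K>2\sigma/\delta$, the other three terms are controlled by (10) and Lemma 7(d). Since $\delta$ is arbitrary, Lemma 7(a) gives
$$\lim_{K\to\infty}\limsup_{\varepsilon\to0}\limsup_{n\to\infty}\mathbb P(|\Phi(T_n)|>\eta\lambda_n)=0.\tag{11}$$

**The limit.** By (F3) and the local limit theorem, on $T_n$,
$$\lambda_n^{-1}q_s^2\sum_{u\prec v}\tilde p_t(S_u-S_v)\Rightarrow\alpha_\varepsilon.$$
By (2), $\overline{J^{r,t}}=\sum_{r<j\le2r}(1+(j-1)\sigma^2/2)\tilde p_{t+j}(0)$. By (6) and Lemma 5(a), $q_r-q_{2r}\sim q_r^2\overline{J^{r,0}}$. Riemann sums now give
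$$\frac{nq_s^2}{\lambda_n}\sum_r\overline{J^{r,t}}\to\int_0^Kxg_{x+\varepsilon}(0)\,dx,\qquad\frac{n(q_s-q_{Ks})}{\lambda_n}\to\int_1^Kxg_x(0)\,dx .$$
Insert these limits into the definition of $\Phi$. By (11) and Proposition 1, which is proved independently in §8,
$$\frac{R_n-nq_s}{\lambda_n}\Rightarrow-\lim_{\varepsilon\to0}\Big(\alpha_\varepsilon-\int_0^1xg_{x+\varepsilon}(0)\,dx\Big).\tag{12}$$

For $d=5$, (3) lets us take $K=\infty$ in the second Riemann sum. This proves Theorem 2(2).

For $d=4$, (4) gives $\lambda_n\sim8\pi^2an/\log^2n$. Theorem 2(1) then follows from (12) and the expansion of $q_s$ proved in §7.

## 6. Dimensions six and higher

Say that functionals $X_n(T)$ have *property $\mathrm G(\kappa)$* if
$$\sqrt n\;\mathbb Ef(|T|/n,X_n)\to\int_0^\infty\mathbb Ef(x,\kappa\sqrt x\,\mathcal N)\frac{dx}{\sigma\sqrt{2\pi x^3}}$$
for every bounded continuous $f$ supported in a strip $[x_0,x_1]\times\mathbb R$ with $x_0>0$.

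### 6.1 A Gaussian limit for local functionals

**Lemma 8.** Let $\phi_n$ be $\ell_n$-local, and put $M_n=1+[\phi_n]_{\ell_n,2}+[\phi_n]_{\ell_n,4}$. If $\Gamma(\phi_n)\to\kappa^2$ and $\ell_nM_n^5=o(\sqrt n)$, then $\phi_n^\circ(T)/\sqrt n$ has property $\mathrm G(\kappa)$.

*Proof.* Drop the index $n$. Let $\psi=\phi^\circ-\beta\zeta$, with $\beta=O(M)$ chosen so that $\langle\psi,\zeta\rangle=0$. Since $\zeta(T)=-1$, it suffices to treat $\psi(T)$.

Choose a multiple $L$ of $\ell$ with $\ell M^2\ll L\ll\sqrt n/M^3$. The variable $V=\psi([\ell,L-\ell))$ is centered and depends only on the generations up to $L$. By (5) and Lemma 5,
$$\mathbb EV^2=(\kappa^2+o(1))L,\qquad\mathbb E[V(Z_L-1)]=o(L),\qquad\mathbb E|V|^3\le CM^3L^2.\tag{13}$$

Let $F=\sum_{w:\,L\text{ divides }|w|}V(T^w)$. On $\{\mathrm{ht}(T)<K\sqrt n\}$, the difference $\psi(T)-F$ agrees with a sum over $O(K\sqrt n/L)$ blocks of length $\ell$. By Lemma 5(c), that sum has second moment $o(\sqrt n)$. Also $\sqrt n\,\mathbb P(\mathrm{ht}(T)\ge K\sqrt n)\le C/K$. So it suffices to treat $F/\sqrt n$.

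Fix $u>0$ and $\lambda\in\mathbb R$, and write
$$e^{-y}=\mathbb E\exp(i\lambda F/\sqrt n-u|T|/n).$$
We may take $\operatorname{Re}y\ge0$ and $y=O(n^{-1/2})$. Indeed, $\mathbb E(1-e^{-u|T|/n})=O(n^{-1/2})$. Moreover, outside an event of probability $O(n^{-1/2})$, $F$ equals its restriction to $|w|<\sqrt n$, which is centered with variance $O(\sqrt n)$.

The branching property at generation $L$ gives
$$1=\mathbb E\exp\big(i\lambda V/\sqrt n-uN_L/n-y(Z_L-1)\big).$$
The real part of the exponent is bounded above. Expand to second order, bounding the remainder by third moments. By (1) and (13),
$$0=-\frac{uL}n-\frac{\lambda^2\kappa^2L}{2n}+\frac{\sigma^2y^2L}2+o(L/n).$$
Therefore
$$\sqrt n\,(1-e^{-y})\to\frac{\sqrt{2u+\lambda^2\kappa^2}}\sigma=\int_0^\infty\big(1-e^{-ux-\lambda^2\kappa^2x/2}\big)\frac{dx}{\sigma\sqrt{2\pi x^3}}.$$

Subtract this relation at $u+1$ from the one at $u+2$. This gives convergence of the Fourier–Laplace transforms of the finite measures obtained by weighting the law of $(|T|/n,F/\sqrt n)$ by $\sqrt n\,e^{-x}(1-e^{-x})$. The continuity theorem finishes the proof. ∎

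### 6.2 The variance constant in dimension six

**Lemma 9.** Let $d=6$. Let $r_0\asymp\log^2n$ and $r_1\asymp\sqrt n/\log^{200}n$ be powers of two, and let $\phi=\sum J^{r,0}$, summed over powers of two in $[r_0,r_1)$. Then $\Gamma(\phi)\sim\frac14\sigma^6c_Q^2\log n$.

*Proof.* Put $\Lambda=\log(r_1/r_0)$. Assign each pair to its common ancestor:
$$f_w=\sum_{u\prec v,\ u\wedge v=w,\ r_0<\rho(u,v)\le r_1}\tilde p_0(S_u-S_v).$$
The difference $f([0,L))-\phi([0,L))$ is a sum of $Z_{L-r_1}$ independent copies of a fixed square-integrable variable. As $L\to\infty$ it equals $\beta Z_L+O(1)$ in $L^2$, for some $\beta$. Hence $\Gamma(f)=\Gamma(\phi)$ and $\bar f=\bar\phi=O(1/r_0)$.

The value $f_w$ depends only on $T^w$. Writing $\varnothing$ for the root, we therefore have
$$\langle f,\zeta\rangle=\sum_{k\ge0}\mathbb E[f_\varnothing\zeta(\{k\})],\qquad\langle f,f\rangle=\mathbb E[f_\varnothing f^\circ_\varnothing]+2\sum_{k\ge1}\mathbb E[f_\varnothing f^\circ(\{k\})].$$
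Expand $f_\varnothing$ over paths. Vertices off the path contribute zero, because their subtrees are independent copies of $T$.

Paths of length $x$ have total weight (2), and $\tilde p_x(0)=c_Qx^{-3}(1+O(1/x))$. At a vertex with one skeleton child, $\zeta$ has mean $\sigma^2$. Thus
$$\langle f,\zeta\rangle=\tfrac12\sigma^4c_Q\Lambda+O(1/r_0).$$

In $\langle f,f\rangle$, centering contributes $O(\Lambda/r_0)$. What remains is the sum over ordered pairs of intersecting paths, rooted at the oldest vertex of their union. Paths of lengths $x,y$ with just one common vertex form $O(xy(x+y))$ skeletons. They also contribute $O(\Lambda/r_0)$ in total.

For $z\ge1$, put $\Sigma=A+B+z$ and $m=1+A+B$. The skeletons with given $(A,B,z)$ have total weight
$$\tfrac12\sigma^6AB\Sigma+O(m\Sigma).$$
To see this, choose one of two matchings of the endpoints, a splitting of each of $A$ and $B$ into two lengths, and the position of the root. Generically the eight plane orders have total weight $\sigma^6$. Divide by four to impose $u\prec v$ and $u'\prec v'$. Nongeneric choices have one fewer free parameter.

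By Lemma 4, the contribution of $(A,B,z)$ is the integral of $\frac12\sigma^6c_Q^2AB\Sigma D^{-3}$ over the unit cube at that point, up to an error $O(m\,m_3(m_2m_3)^{-3})$. These errors sum to $O(1)$:

* Triples with $m_2\ge r_0/2$ give $C\sum m_3^{-1}m_2^{-2}=O(\Lambda/r_0)$.
* If $m_2<r_0/2$, then $z$ is the largest of the three and $m\le2m_2$. These triples give $C\sum m_3^{-2}m_2^{-1}=O(1)$.

The layers where $z<1$, or where $A+z$ or $B+z$ is within $2$ of $r_0$ or $r_1$, contribute $O(\Lambda/r_0)$ to the integral. Consequently
$$\Gamma(\phi)=\frac{\sigma^6c_Q^2}4\iint_{[r_0,r_1]^2}\mathcal K(x,y)\,dx\,dy+O(1),$$
where
$$\mathcal K(x,y)=\int_0^{\min(x,y)}\frac{2(x-z)(y-z)(x+y-z)}{(xy-z^2)^3}\,dz-\frac1{xy}.$$

We claim that $\int_\varepsilon^1\mathcal K(x,1)\,dx\to1$ as $\varepsilon\to0$. By scaling, the region $z<\varepsilon$ contributes in the limit
$$\int_0^1\!\int_1^\infty2(x-z)x^{-3}\,dx\,dz=\tfrac32.$$
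For $z>\varepsilon$, direct integration gives
$$\int_z^1\frac{2(x-z)(1-z)(1+x-z)}{(x-z^2)^3}\,dx=\frac1z+2(1-z)\log\frac{1+z}z+2-\frac4{1+z}-\frac3{(1+z)^2}.$$
The term $1/z$ cancels $\int_\varepsilon^1dx/x$. The other terms integrate over $(0,1)$ to
$$(4\log2-1)+2-4\log2-\tfrac32=-\tfrac12.$$
This proves the claim. Since $\mathcal K$ is symmetric and homogeneous of degree $-2$, its double integral is asymptotic to $2\Lambda\sim\log n$. ∎

### 6.3 Proof of Theorem 2(3,4)

Let $a_n=\sqrt{n\log n}$ for $d=6$ and $a_n=\sqrt n$ for $d\ge7$. We first show that $X_n=(R(T)-q|T|)/a_n$ has property $\mathrm G(\kappa)$. Summing over $r=\frac12,1,2,4,\dots$,
$$R(T)-q|T|=-\sum_r(Y^r)^\circ(T).$$

We may restrict to $|T|\le x_1n$ and $\mathrm{ht}(T)<K\sqrt n$, letting $K\to\infty$ at the end. For $r>2K\sqrt n$, $Y^r$ then vanishes. By (3), these scales contribute $O(n^{2-d/4})=o(a_n)$.

At the other scales, suppose we discard functionals $\psi^r$. Lemma 5(b) gives
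$$\sqrt n\;\mathbb P\Big(\Big|\sum_r(\psi^r)^\circ([0,K\sqrt n))\Big|>\eta a_n\Big)\le\frac{C_K\,n}{\eta^2a_n^2}\Big(\sum_r[\psi^r]\Big)^2.\tag{14}$$

**The case $d\ge7$.** By Proposition 6, $\sum_r[Y^r]<\infty$. Hence $\kappa^2=\lim_j\Gamma(\chi^{2^j})$ exists. Apply Lemma 8 to $\chi^{2^j}$ for fixed $j$, and let $j\to\infty$ using (14). This gives $\mathrm G(\kappa)$.

**The case $d=6$.** Take $r_0,r_1$ as in Lemma 9. Put $t(r)=r/\log^8r$ and
$$\phi_n=-\frac{q^2}{\sqrt{\log n}}\sum_{r_0\le r<r_1}(J^{r,t(r)})^\circ .$$
There are $O(\log\log n)$ relevant scales outside $[r_0,r_1)$, each with $[Y^r]\le C$. Inside this interval, (6) and (3) give
$$[Y^r-q^2J^{r,t(r)}]+[J^{r,t(r)}-J^{r,0}]\le C\log^{-2}r,$$
which is summable over dyadic $r$. So (14) lets us replace $X_n$ by $\phi_n(T)/\sqrt n$. Lemma 9 gives $\Gamma(\phi_n)\to\kappa^2$, where
$$\kappa=\tfrac12q^2\sigma^3c_Q=\frac{q^2\sigma^3}{16\pi^3\sqrt{\det Q}}.$$
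From $\tilde p_t\le Ct^{-3}$ and (1), we get $[J^{r,t(r)}]_{2r,p}\le C\log^{24}r$ for $p=2,4$. By Lemma 5(b), $M_n\le C\log^{25}n$. Lemma 8 now gives $\mathrm G(\kappa)$.

**Exact size.** Under $\mathbb P_1$, the range of the whole tree is $R(T^{(0)})+R(T^{(1)})-\mathcal O$, where $\mathcal O$ counts the sites visited by both parts. By Lemma 7(b) and (F2),
$$\mathbb E_1\mathcal O\le C\sum_{j,k\ge0}(1+j)\,p_{j+k}(0)\,\mathbb E_1Z_k(T^{(1)})\le C\sum_k\frac{\mathbb E_1Z_k(T^{(1)})}{1+k}\le C\sqrt{\delta n}.$$
For the last inequality, split the sum at $k=\sqrt{\delta n}$.

By $\mathrm G(\kappa)$ and Lemma 7(c), $X_n(T^{(0)})$ converges to a mixture of centered Gaussians with variances in $[(1-2\delta)\kappa^2,\kappa^2]$. Likewise $X_n(T^{(1)})$ converges to a mixture with variances at most $2\delta\kappa^2$. Letting $\delta\to0$ and using Lemma 7(a), we get $(R_n-qn)/a_n\Rightarrow\kappa\mathcal N$.

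**Positivity of $\kappa$ for $d\ge7$.** As in [BH], we use leaves that step back to the site of their grandparent. Let $\xi_v$ be the step into $v$. Let $\mathcal G$ be generated by the genealogy and the steps into non-leaves. Given $\mathcal G$, the leaf steps are independent.

For a leaf $v$, let $\Delta_v^r$ be the decrease in $\sum_w\chi_w^r$ when $v$ is deleted. This is a local functional, and the sum after deletion does not depend on $\xi_v$. For independent inputs, $\operatorname{Var}F\ge\sum_v\operatorname{Var}\mathbb E[F\mid\xi_v]$. Apply this conditionally on $\mathcal G$ to $F=(\chi^r-\beta\zeta)^\circ([0,L))$, divide by $L$, and let $L\to\infty$. We obtain, in $T^*$,
$$\Gamma(\chi^r)\ge\mathbb E\Big[\mathbf 1_{\{o\text{ is a leaf}\}}\big(\mathbb E[\Delta_o^r\mid\mathcal G,\xi_o]-\mathbb E[\Delta_o^r\mid\mathcal G]\big)^2\Big].$$

The number of vertices at $S_o$ is integrable and bounds $|\Delta_o^r|$. Hence, on the event that $o$ is a leaf, $\Delta_o^r\to\mathbf 1_{\mathcal U}$ in $L^1$. If $\kappa=0$, it follows that
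$$\mathbb P(\mathcal U\mid\mathcal G,\xi_o)=\mathbb P(\mathcal U\mid\mathcal G).$$
The left side vanishes when $\xi_o=-\xi_{o_1}$. By symmetry of $\theta$, this has positive probability given $\mathcal G$ whenever $o$ is a leaf. Thus $\mathbb P(\mathcal U)=0$, contradicting §2.3. ∎

## 7. The centering in dimension four

We prove Theorem 3, and that for some constant $c'$,
$$q_L=\frac a{2\log L}+\frac{a\log\log L+c'+o(1)}{\log^2L}.\tag{15}$$
Substituting $L=\lfloor\sqrt n/\sigma\rfloor$ into (15) and using (12) then proves Theorem 2(1).

**Step 1: the killing position.** Let $U(x)=\mathbb P(T\text{ visits }x)$. Decomposing according to the first visitor gives $U(x)=\sum_k\mathbb P(\tau>k,W_k=x)$. Let $\nu$ be the law of $W_\tau$, and $G=\sum_jp_j$. The Markov property gives
$$U=G-G*\nu,\qquad\nu=\mathbf r\cdot(\theta*U).$$
The mean number of left subtrees at an ancestor is $\sigma^2/2$. Hence, for $x\ne0$,
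$$\mathbf r=\tfrac{\sigma^2}2(\theta*U)\,(1+O(\theta*U)).$$
We also use the Green function estimate [LaLi, Theorem 4.3.5]
$$G(x)=\frac{1+O(\|x\|^{-1/2})}{2\pi^2\sqrt{\det Q}\,\|x\|^2}.$$

Write $t=\log\|x\|$, and put
$$f(x)=\frac{4U(x)}{aG(x)},\qquad m(t)=\frac4a\,\nu(\{y:\|y\|>e^t\}).$$
Then (Z1) says that $f(x)\sim1/t$. Up to a relative error polynomially small in $\|x\|$,
$$\frac4a\nu(x)=\frac{(\theta*f)(x)^2}{2\pi^2\sqrt{\det Q}\,\|x\|^4}.\tag{16}$$
In polar coordinates, $dx/(2\pi^2\sqrt{\det Q}\|x\|^4)$ is $dt$ times the uniform probability on the sphere.

Suppose that $f(x)=t^{-1}(1+\mathrm{err})$, where $\mathrm{err}$ stands throughout either for $o(1)$ or for $O(\log t/t)$. By (16), $m(t)=t^{-1}(1+\mathrm{err})$. Since $\nu$ has total mass one,
$$f(x)-m(t)=\frac4a\sum_y\nu(y)\Big(\mathbf 1_{\{\|y\|\le\|x\|\}}-\frac{G(x-y)}{G(x)}\Big).$$
Terms with $|\log\|y\|-t|>10\log t$ contribute $O(t^{-10})$. For the others, use (16) and replace the sum by an integral, at a cost exponentially small in $t$.

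The limiting kernel is absolutely integrable against $dy/\|y\|^4$. By Newton's theorem, its spherical mean is $0$ for $\|y\|<\|x\|$ and $-\|x\|^2/\|y\|^2$ for $\|y\|>\|x\|$. Thus
$$f(x)=m(t)-\frac{1+\mathrm{err}}{2t^2}.\tag{17}$$

Insert (17) into (16). Uniformly for $z\in[0,1]$,
$$m(t)-m(t+z)=\Big(1-\frac{1+\mathrm{err}}t\Big)\int_t^{t+z}m(t')^2dt'+O(e^{-ct}).$$
In particular $m(t')=m(t)-(t'-t)m(t)^2+O(t^{-3})$ on this interval. So the integral equals $z\,m(t)m(t+z)+O(t^{-4})$, and
$$\frac1{m(t+z)}-\frac1{m(t)}=z-\frac zt+\frac{\mathrm{err}}t .$$

With $\mathrm{err}=o(1)$, this gives $1/m(t)=t+O(\log t)$. By (17), we may now repeat the argument with $\mathrm{err}=O(\log t/t)$. The errors become summable, so
$$1/m(t)=t-\log t+c_0+o(1).\tag{18}$$
Equations (17) and (18) prove Theorem 3. They also show that $\mathbb P(\|W_\tau\|>\sqrt L)$ has an expansion of the form (15).

**Step 2: from position to time.** Put
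$$E_L=\frac1L\sum_{k<L}\mathbb P(\tau>k)=\mathbb E\min(\tau/L,1).$$
Then
$$E_L-\mathbb P(\|W_\tau\|>\sqrt L)=\sum_{j\ge1}\mathbb E\Big[\mathbf 1_{\{\tau\ge j\}}\mathbf r(W_j)\big(\min(j/L,1)-\mathbf 1_{\{\|W_j\|>\sqrt L\}}\big)\Big].\tag{19}$$
We have $\mathbf r(x)\sim1/(\|x\|^2\log\|x\|)$. The Markov property at time $\lfloor j/2\rfloor$ gives, for $j\ge2$,
$$\mathbb P(\tau\ge j,W_j=x)\le\frac C{j^2\log j},\qquad\text{and hence}\qquad\mathbb P(\tau=j)\le\frac C{j\log^2j}.$$
Together with $\mathbb P(\tau\ge j)\le C/\log j$, these bounds show that the terms of (19) with $j\notin[\varepsilon L,L/\varepsilon]$ total $O(\varepsilon/\log^2L)$.

Given $\tau\ge j$, the variable $W_j/\sqrt j$ converges in law to $\mathcal N(0,Q)$. Indeed, the conditioning event can be replaced by the larger event $\{\tau>j/\log^2j\}$, which has asymptotically the same probability. On that event the first $j/\log^2j$ steps are negligible by Chebyshev's inequality, and the later steps are unconditioned.

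The pointwise bound above controls the singularity of $\mathbf r$ at the origin. So the terms with $j\in[\varepsilon L,L/\varepsilon]$, multiplied by $\log^2L$, form a convergent Riemann sum. Hence $\log^2L$ times (19) converges.

**Step 3: from time to tree distance.** With $r\in L2^{\mathbb Z}\cap[\frac12,\infty)$,
$$L(q_L-E_L)=\sum_{r<L}\mathbb E(Y^r)^\circ([0,L))+\sum_{r\ge L}\mathbb EY^r([0,L)).\tag{20}$$
Both $Y^r$ and $J^{r,0}$ vanish unless the height exceeds $r/2$. By Cauchy–Schwarz, any linear combination $\phi$ of them satisfies $\mathbb E|\phi(I)|\le C[\phi]$ for intervals $I\subset[0,2\lceil2r\rceil)$.

In the first sum of (20), only generations below $\lceil2r\rceil$ contribute. Each term is therefore $O(b_r)$, and the scales $r\le\varepsilon L$ total $O(\varepsilon L/\log^2L)$.

For fixed $r/L$, (6) lets us replace $Y^r$ by $q_r^2J^{r,0}$ at a cost $o(L/\log^2L)$. By the skeleton formula, $L^{-1}\mathbb EJ^{r,0}([0,L))$ and $\overline{J^{r,0}}$ are convergent Riemann sums.

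For the largest scales, let $K\ge2$ be a power of two and $h=\lfloor\sqrt L\rfloor$. Considering the first visitor to $S_v$ gives
$$\sum_{r\ge KL}Y_v^r=\chi_v^{KL}-\chi_v^\infty\le\sum_{u\prec v,\ \rho(u,v)>KL}\chi_u^h\chi_v^h\mathbf 1\{S_u=S_v\}.$$
For each value of $\rho(u,v)$, there are $O(L^2)$ skeletons with $|v|<L$, and $O(Lh)$ of them have a leg at most $2h$. By (I), these scales contribute at most
$$\frac{C(L^2q_h^2+Lh)}{KL}=O\Big(\frac L{K\log^2L}\Big).$$

Hence $(q_L-E_L)\log^2L$ converges. With Steps 1 and 2, this proves (15). ∎

## 8. Proof of Proposition 1

**Existence.** By (F4), $\mathbb E\alpha_\varepsilon=\int_0^\infty xe^{-x^2/2}g_{x+\varepsilon}(0)\,dx$. Its difference from the counterterm in Proposition 1 converges as $\varepsilon\to0$.

Apply (F4) with four points. In one shape the two paths are disjoint, and in the other two they overlap. With $\Sigma=A+B+z$,
$$\begin{aligned}(2\pi)^d\operatorname{Cov}(\alpha_\varepsilon,\alpha_{\varepsilon'})={}&\iint\frac{xy\,e^{-(x^2+y^2)/2}(e^{-xy}-1)}{((x+\varepsilon)(y+\varepsilon'))^{d/2}}\,dx\,dy\\&+2\iiint\frac{AB\,\Sigma\,e^{-\Sigma^2/2}}{D(A+\varepsilon,B+\varepsilon',z)^{d/2}}\,dA\,dB\,dz .\end{aligned}$$
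The first integrand is dominated by $(xy)^{2-d/2}e^{-(x^2+y^2)/2}$.

For the second, let $y_1\le y_2\le y_3$ be $A,B,z$ in increasing order. Since $D\ge AB$ and $D\ge y_2y_3$, the integrand is at most $3y_3(y_2y_3)^{1-d/2}e^{-y_3^2/2}$. Integrating over $y_1,y_2$ leaves $Cy_3^{5-d}e^{-y_3^2/2}$.

Both bounds are integrable for $d\le5$. So the covariance converges as $\varepsilon,\varepsilon'\to0$, which proves convergence in $L^2$.

**Non-Gaussianity.** Condition on the subtree $\mathcal T_k$ spanned by $k$ uniform points. Let $L$ be its total length and $\Delta$ its diameter, and suppose $L\ge2$. Sample two more points, and let $X$ be their distance.

By (F4), they are attached successively by new branches, each of conditional mean length at most $1/L$. Hence $\mathbb E[X\mid\mathcal T_k]\le\Delta+2/L$. On the event that the second branch attaches to the first, (F4) shows that $X$ has sub-probability density $xe^{-Lx-x^2/2}$, of total mass at most $L^{-2}$.

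The contribution of this event to $\mathbb E[\alpha_\varepsilon\mid\mathcal T_k]$, minus the counterterm, is at least $-C\sqrt L$. By Markov's inequality, with conditional probability at least $1/4$ this event fails and $X\le2(\Delta+2/L)$. Letting $\varepsilon\to0$,
$$\mathbb E[\gamma_d\mid\mathcal T_k]\ge c(\Delta+1/L)^{-d/2}-C\sqrt L .$$

Let $k$ be a large power of two. The complete binary shape has $k!/2^{k-1}$ labellings, so it has probability at least $4^{-k}$. Given the shape, $L^2$ is chi-squared with $2k-2$ degrees of freedom, and the edge lengths divided by $L$ are uniform on the simplex. Hence, given the complete shape, with probability tending to one,
$$\sqrt k\le L\le2\sqrt k,\qquad\Delta\le k^{-1/2}\log^3k.$$

We have found events $\mathcal A_k$ with
$$\mathbb P(\mathcal A_k)\ge\tfrac124^{-k},\qquad\mathbb E[\gamma_d\mid\mathcal A_k]\ge c\,k^{d/4}/\log^8k .$$
A Gaussian or constant variable has conditional mean $O(\sqrt k)$ on any event of this probability. So $\gamma_d$ is neither. ∎
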